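# Quadratic gaps and geometric finiteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a representation of a finitely generated group into $\mathrm O^+(n,1)$ has finite kernel and discrete, geometrically finite image if and only if its first singular value gap grows at least quadratically in the word length. This is the converse of an inequality of Floyd. In this setting it gives a criterion for relative domination and relative hyperbolicity in which no peripheral subgroups are prescribed. When the injectivity radius is bounded below, we show that growth with exponent $2-\epsilon_n$ already forces convex cocompactness, where $\epsilon_n>0$ depends only on $n$.

## 1. Introduction

Convex cocompactness can be read off from singular values. Let $\Gamma$ be a finitely generated group with word length $|\cdot|$, and let $\rho:\Gamma\to\mathrm{GL}(d,\mathbb R)$ be a representation. If $\frac{\sigma_1}{\sigma_2}(\rho(\gamma))$ grows exponentially in $|\gamma|$, then $\Gamma$ is hyperbolic and $\rho$ is Anosov [KLP, BPS]. Nothing needs to be known about $\Gamma$ in advance.

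The corresponding criteria for geometric finiteness need more input. The relatively dominated representations of Zhu [Zhu] come with a given collection of peripheral subgroups, and the gap is compared with distance in the associated cusped space. Several further hypotheses are placed on the peripheral subgroups, including a *quadratic gaps* condition along peripheral excursions. See [KL, ZZ] for related formulations. One would like a criterion that finds the cusps by itself.

We show that for real hyperbolic space the quadratic gap alone does this.

**Theorem 1.1** (§6). *Let $\Gamma$ be finitely generated, let $n\ge2$, and let $\rho:\Gamma\to \mathrm O^+(n,1)=\mathrm{Isom}(\mathbb H^n)$ be a representation. The following are equivalent.*

1. *There is $c>0$ such that $\frac{\sigma_1}{\sigma_2}(\rho(\gamma))\ge c|\gamma|^2$ for all $\gamma\in\Gamma$.*
2. *The kernel of $\rho$ is finite, and its image is discrete and geometrically finite.*

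In particular, (1) forces $\Gamma$ to be finitely presented and hyperbolic relative to its cusp stabilizers [Bow12]. If $\Gamma$ is torsion-free and non-elementary, then $\rho$ is dominated relative to these stabilizers [Zhu, §8.1]. By contrast, for $n\geq4$ a finitely generated discrete subgroup of $\mathrm O^+(n,1)$ need not even be finitely presented [KP].

Parabolic elements realize the exponent $2$. In the absence of thin parts, this exponent can be lowered by a definite amount.

**Theorem 1.2** (§7). *For each $n\ge 2$ there is $\epsilon_n>0$ with the following property. Let $\Gamma<\mathrm O^+(n,1)$ be finitely generated, discrete and torsion-free, and suppose the injectivity radius of $\mathbb H^n/\Gamma$ has a positive lower bound. If $\frac{\sigma_1}{\sigma_2}(\gamma)\ge c|\gamma|^{2-\epsilon_n}$ for some $c>0$ and all $\gamma$, then $\Gamma$ is convex cocompact.*

For a suitable basepoint $o$ we have $\frac{\sigma_1}{\sigma_2}(\gamma)=e^{d(o,\gamma o)}$. So by Selberg's lemma, every infinite finitely generated subgroup of a convex cocompact group (for example, of a uniform lattice) satisfies
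$$\liminf_{|\gamma|\to\infty}\frac{d(o,\gamma o)}{\log|\gamma|}\in[0,2-\epsilon_n]\cup\{\infty\}.$$

Condition (1) reads $d(o,\gamma o)\ge2\log|\gamma|-C$. That geometrically finite groups satisfy this inequality is due to Floyd [Flo]; see [Tuk] for higher dimensions and [MS, §3] for an exposition. Our contribution is the converse. The closest earlier work that we know is Yamaguchi's study of word length, displacement and limit points [Yam]. We claim no priority for Theorem 1.1 in the case of three-dimensional groups of bounded geometry, but we know of no proof of the general statement, even for $n=3$. Characterizations of geometric finiteness by escaping geodesics appear in [KLiu, YY].

The main tool is a recurrence theorem. If $\Gamma$ is not convex cocompact, then (1) produces long, almost rectifiable chains of orbit points along the boundaries of large balls that miss the orbit. At most scales, such a chain lies under a totally geodesic plane on which a certain distance function is a Busemann function. We show that these planes can rarely branch from one another. An entropy count then forces the chain to be nearly periodic, and this is where the cusps come from. The multiscale entropy argument is in the spirit of [HS]. The comparison of nearby planes takes its cue from [Rat] and from Mather's graph theorem [Mat].

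We do not prove a version in higher rank, or for the other rank-one groups.

Background is collected in §2, and §3 contains the computation that restricts branching. We prove the recurrence theorem in §4 and apply it to paths in §5. The main theorems are proved in §§6–7, and §8 discusses higher rank. Appendix A contains two counting lemmas.

## 2. Kleinian groups

### 2.1. Coordinates

Put $m=n-1$ and $G=\mathrm{Isom}(\mathbb H^n)$. We use upper half-space coordinates $(z,h)\in\mathbb R^m\times(0,\infty)$, changing them when convenient, and call $h$ the *height*. For $r\ge h,h'$,
$$d((z,h),(z',h'))\le\log\frac rh+\log\frac r{h'}+\frac{|z-z'|}r.\tag{2.1}$$

Let $\tau_t$ be translation by $te_1$. For $w\in\mathbb R^m\setminus\{0\}$ put $w^*=w/|w|^2$ and define $\nu_w\in G$ by
$$\nu_w(x)=\frac{x+|x|^2w^*}{1+2\langle x,w^*\rangle+|x|^2|w^*|^2}.\tag{2.2}$$
This map divides heights by the denominator in (2.2). It sends $\infty$ to $w$, and its inverse is $\nu_{-w}$. Conjugating it by a dilation rescales $w$. Set $\nu_\infty=\mathrm{id}$.

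Let $\mathcal V_\eta$ consist of the products $\nu_ws$, where $|w|\ge1/\eta$ and $s(x)=b+\Lambda x$ is a similarity in $G$ with $|b|,\|\Lambda-\mathrm{id}\|\le\eta$. These sets form a neighborhood basis of the identity in $G$.

### 2.2. Thin parts and geometric finiteness

We use the following facts from [Bow93]. Let $\Gamma<G$ be discrete and torsion-free, and write $\mathcal O=\Gamma o$. Each nontrivial element lies in a unique maximal elementary subgroup $P$, which is its own normalizer. Either $P$ is cyclic loxodromic, or it is parabolic. In the parabolic case, put its fixed point at $\infty$; then $P$ acts on $\mathbb R^m$ by Euclidean isometries, cocompactly on some invariant affine subspace.

Fix $\mu>0$ below the Margulis constant. A point $x$ is *thin* if a nontrivial element moves it less than $\mu$, and *thick* otherwise. All such elements lie in one maximal elementary subgroup $P(x)$, and $P(x)$ is locally constant on the thin set.

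The group $\Gamma$ is geometrically finite exactly when the thick points in the convex hull of its limit set lie at bounded distance from $\mathcal O$. It is convex cocompact exactly when the whole hull does.

**Lemma 2.1.** *For each $D$, the pairs $(p,P(x))$ with $p\in\mathcal O$, $x$ thin and $d(p,x)\le D$ form finitely many $\Gamma$-orbits. For fixed $P=P(x)$, the points $p$ that occur form finitely many $P$-orbits.*

*Proof.* If $p=o$, then $P(x)$ contains one of the finitely many nontrivial elements moving $o$ at most $2D+\mu$. The second statement follows because $P$ is its own normalizer. ∎

### 2.3. Bridges

**Lemma 2.2.** *There is $c_0=c_0(n)$ such that every point $x$ in the convex hull of the limit set lies within $c_0$ of a segment $[a,b]$, with $a,b\in\mathcal O$, whose midpoint $y$ satisfies*
$$d(y,\mathcal O)\ge\tfrac12d(a,b)-c_0.$$

We call such a segment a *bridge*.

*Proof.* Let $\delta$ be a sufficiently large hyperbolicity constant, and write $(\cdot|\cdot)_x$ for the Gromov product. Let $a$ be an orbit point nearest to $x$. Since $x$ is uniformly close to a geodesic joining two limit points, there are arbitrarily distant $b_0\in\mathcal O$ with $(a|b_0)_x\le c_1=c_1(n)$. Choose one with $d(x,b_0)\ge c_2:=c_1+2\delta$.

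Parametrize $[x,b_0]$ by arclength as $x_t$. Let $s$ be the first time at which $x_s$ has a nearest orbit point $b$ with $(b|b_0)_x\ge c_2$. Then $(a|b)_x\le c_1+\delta$, so $x$ is uniformly close to $[a,b]$.

For $t<s$, an orbit point $a'$ nearest to $x_t$ satisfies $(a'|x_t)_x\le(a'|b_0)_x<c_2$. Hence $d(x_t,\mathcal O)\ge d(x,\mathcal O)+t-2c_2$. This also holds at $t=s$, so both $a$ and $b$ are within $d(x_s,\mathcal O)+2c_2$ of $x_s$. By hyperbolicity,
$$d(x_s,y)\le d(x_s,\mathcal O)+2c_2-\tfrac12d(a,b)+\delta .$$
The triangle inequality gives the required bound on $d(y,\mathcal O)$. ∎

## 3. Calibrated planes

Let $u:\mathbb H^n\to\mathbb R$ be $1$-Lipschitz.

**Definition 3.1.** An element $F\in G$ is *calibrated* if $u(F(xe_1,h))+\log h$ is constant for $x\in\mathbb R$ and $h>0$.

**Lemma 3.2.** *Suppose $\mathrm{id}$, $\nu_\omega$ and $\tau_t\nu_{\omega'}$ are calibrated, where $\omega,\omega'\in\mathbb R^m\setminus\{0\}$ and $t\ne0$. Then*
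$$|\omega-\omega'|^2+t^2\ge|\omega'|^2.$$

*Proof.* Normalize $u$ so that the constant for $\mathrm{id}$, and hence for $\tau_t$, is zero. Since $d(\nu_w(0,h),(0,h))\to0$ as $h\to0$, the constants for $\nu_\omega$ and $\tau_t\nu_{\omega'}$ are zero too.

Let $F$ be calibrated with constant zero. Comparing $F(z,h)$ with $F(0,r)$ by (2.1) and letting $r\to\infty$ gives $u(F(z,h))\le-\log h$ for every $(z,h)$. So if $F'$ is also calibrated with constant zero, then $F^{-1}F'$ does not increase the height of any point $(xe_1,h)$.

Apply this to $\nu_\omega^{-1}$ and let $h\to0$. We get $1-2x\langle e_1,\omega^*\rangle+x^2|\omega^*|^2\ge1$ for all $x$, so $\omega\perp e_1$. In the same way, $\omega'\perp e_1$.

Now apply it to $\nu_\omega^{-1}\tau_t\nu_{\omega'}$ at $(-te_1,h)$, again letting $h\to0$. The map $\tau_t\nu_{\omega'}$ divides heights there by $q=1+t^2|\omega'^*|^2$. It sends $-te_1$ to
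$$p=q^{-1}\big(t^3|\omega'^*|^2e_1+t^2\omega'^*\big),\qquad\text{with}\quad |p|^2=q^{-1}t^4|\omega'^*|^2.$$
Therefore
$$1\le q\big(1-2\langle p,\omega^*\rangle+|p|^2|\omega^*|^2\big)=1+t^2\,\frac{|\omega-\omega'|^2+t^2-|\omega'|^2}{|\omega|^2|\omega'|^2}.\qquad∎$$

## 4. A recurrence theorem

Let $\Gamma<G$ and $\mathcal O=\Gamma o$. Suppose we are given $z_0,\dots,z_{2^K}\in\mathbb R^m$ and $\gamma_0,\dots,\gamma_{2^K-1}\in\Gamma$. For each dyadic interval $I=[a,b]\subset[0,2^K]$ with integer endpoints, assume that $r_I=|z_b-z_a|$ is positive, and put $x_I=(z_a,r_I)\in\mathbb H^n$.

Choose $j\in\{0,\dots,2^K-1\}$ uniformly at random. Let $I_k$ be the dyadic interval of length $2^{K-k}$ containing $[j,j+1]$, and set
$$r_k=r_{I_k},\qquad x_k=x_{I_k},\qquad \Delta_k=\Big|\log\frac{2r_k}{r_{k-1}}\Big|,\qquad\Delta=\sum_{k=1}^K\Delta_k.$$
The point $x_0$ does not depend on $j$. The horizontal distance from $x_{k-1}$ to $x_k$ is at most $r_{k-1}+r_k$, so
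$$d(x_{k-1},x_k)\le3+\Delta_k.\tag{4.1}$$

**Theorem 4.1.** *There are $\epsilon\in(0,1)$ and $K_0$, depending only on $n$, with the following property. Suppose $K\ge K_0$ and*

* (i) $\mathbb E\,\Delta\le\epsilon K$,
* (ii) $\mathbb E\,d(x_K,\gamma_jo)\le\epsilon K$,
* (iii) $d(x_0,\mathcal O)\ge K\log2-\epsilon K$.

*Then every set $J$ of at least $2^{K-1}$ indices contains at least $2^{K/2}$ indices $j$ for which the points $\gamma_j^{-1}x_0$ lie in a common set of diameter at most $1$.*

The proof occupies the rest of this section. We use the $\Gamma$-invariant $1$-Lipschitz function
$$u(x)=d(x,\Gamma x_0).$$
Let $M$ be a large integer, to be chosen later, and put $B=2^M$. From now on in this section, $k$ runs over the multiples of $M$ with $k+M\le K$. Constants $C$ depend only on $n$ and on any subscripts.

### 4.1. Most intervals are flat

Let $Q=[a,b]$ be a dyadic interval of depth $k$, with descendants $Q_0,\dots,Q_{B-1}$ of depth $k+M$, in order. Choose a similarity $F_Q\in G$ taking $0$ to $z_a$ and $Be_1$ to $z_b$. Thus $x_Q=F_Q(0,B)$. Put $\psi_Q(t,h)=u(F_Q(te_1,h))+\log h$.

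Call $Q$ *flat* if $d(x_{Q_i},F_Q(ie_1,1))\le2$ for all $i$, and
$$|\psi_Q(t,h)-\psi_Q(t',h')|\le\frac{30}h+\frac{30}{h'}+\frac{|t-t'|}B\tag{4.2}$$
for all $t,t'\in[0,B]$ and $h,h'\in[2,B]$.

**Lemma 4.2.** *Under (i)–(iii), we have $\sum_k\mathbb P(I_k\text{ is not flat})\le C_M(\epsilon K+1)$.*

*Proof.* Choose $\theta\in(0,1/B)$ so small that whenever $B$ vectors of length at most $e^\theta$ sum to $Be_1$, their $i$th partial sum is within $1$ of $ie_1$. The function $\phi_j(h)=u(z_j,h)+\log h$ is nondecreasing. Say that $j$ is *regular at $k$* if

* (a) $\Delta_{k+1}+\dots+\Delta_{k+M}\le\theta$;
* (b) $\Delta_{k+M+1}+\dots+\Delta_{k+M+l}\le l/4$ whenever $1\le l\le K-k-M$;
* (c) $\phi_j(r_k)-\phi_j(r_{k+M})\le\theta$.

Condition (b) gives $r_{k+M+l}\le(e^{1/4}/2)^l\,r_{k+M}$. In particular, $z_j$ is at horizontal distance at most $6r_{k+M}$ from $x_{k+M}$.

We claim that $Q$ is flat if each $Q_i$ contains an index that is regular at $k$. Work in the coordinates given by $F_Q$. By (a) and the choice of $\theta$, the point $x_{Q_i}$ has height in $[\frac12,2]$ and horizontal distance at most $1$ from $ie_1$. This gives the first requirement.

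If $j$ is a regular index in $Q_i$ and $t\in[i,i+1]$, then $|z_j-te_1|\le14$. By (c),
$$|\psi_Q(t,h)-\psi_Q(t,B)|\le\theta+\frac{14}h+\frac{14}B\le\frac{30}h .$$
Since $\psi_Q(\cdot,B)$ is $B^{-1}$-Lipschitz, (4.2) follows. This proves the claim, and hence
$$\mathbb P(I_k\text{ is not flat})\le B\cdot\mathbb P(j\text{ is not regular at }k).$$

It remains to count, for fixed $j$, the values of $k$ at which $j$ is not regular. Condition (a) fails at most $\Delta/\theta$ times. Condition (b) fails at most $4\Delta$ times, as one sees by choosing disjoint intervals that witness its failures, greedily from the left.

Put $r_*=e^\Delta r_0$, so that $r_l\le2^{-l}r_*$ for all $l$. For those $k$ satisfying (a) and (b), the intervals $[r_{k+M},r_k]$ have disjoint interiors and lie in $[r_K,r_*]$. Among these $k$, condition (c) therefore fails at most $(\phi_j(r_*)-\phi_j(r_K))/\theta$ times. Now $|z_j-z_0|\le4r_*$, so $u(z_j,r_*)\le\Delta+4$. Also
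$$\log(r_*/r_K)\le K\log2+2\Delta,\qquad u(z_j,r_K)=u(x_K)\ge d(x_0,\mathcal O)-d(x_K,\gamma_jo).$$
By (iii),
$$\phi_j(r_*)-\phi_j(r_K)\le3\Delta+4+\epsilon K+d(x_K,\gamma_jo).$$
Take expectations and use (i) and (ii). ∎

### 4.2. Flat intervals rarely branch

A *site* is a pair $(Q,i)$, where $Q$ is flat and $i$ is an integer with $B/M\le i\le B-B/M$. Its *frame* is $F_Q\tau_i$.

Given $\eta>0$, call $w$ a *branch* of a site with frame $F$ if $w=g(\infty)$ for some
$$g=F^{-1}\gamma F'\in\mathcal V_\eta,$$
where $\gamma\in\Gamma$ and $F'$ is the frame of a site. Let $\beta(Q,i)$ be the number of integers $a\in[0,M]$ for which $(Q,i)$ has a branch with $2^a\le|w|<2^{a+1}$.

**Lemma 4.3.** *For every $\alpha>0$ there are $\eta>0$ and $M_0$, depending only on $\alpha$ and $n$, such that for $M\ge M_0$ every flat $Q$ satisfies $\sum_i\beta(Q,i)\le\alpha^2BM$.*

*Proof.* Partition $\{1\le|\omega|<2\}$ into finitely many *sectors* of diameter at most $\frac12$. Call $a$ *inner* if $M\le2^a\le B/M^2$. All but $O(\log M)$ values of $a$ are inner.

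Fix $\delta>0$. We claim the following for small $\eta$ and large $M$. If $a$ is inner, $\Sigma$ is a sector, and two sites $(Q,i)$ and $(Q,i')$ both have branches in $2^a\Sigma$, then $t=2^{-a}(i'-i)$ cannot satisfy $\delta\le|t|\le\frac12$.

Otherwise, take a sequence of counterexamples with $\eta\to0$ and $M\to\infty$, allowing all the data to vary. Let $g,g'\in\mathcal V_\eta$ give the two branches. Let $\lambda$ be dilation by $2^a$, and let $\tilde u$ be $u\circ F_Q\tau_i\lambda$ minus its value at $(0,1)$. After passing to a subsequence, $\tilde u$ converges locally uniformly to a $1$-Lipschitz function, $t$ converges, and
$$\lambda^{-1}g\lambda\to\nu_\omega,\qquad\lambda^{-1}\tau_{i'-i}\,g'\lambda\to\tau_t\nu_{\omega'}.$$
Here $\omega$ and $\omega'$ lie in the closure of one sector.

Each of $F_Q\tau_i$, $F_Q\tau_ig$ and $F_Q\tau_{i'}g'$ is a $\Gamma$-translate of the frame of a site. Since $u$ is $\Gamma$-invariant, (4.2) applies to each of them. Because $a$ is inner, after rescaling by $\lambda$ the domains in (4.2) exhaust the half-plane, and the errors tend to zero locally uniformly. Hence $\mathrm{id}$, $\nu_\omega$ and $\tau_t\nu_{\omega'}$ are calibrated for the limit function. But $t\ne0$ and $|\omega-\omega'|^2+t^2\le\frac12<|\omega'|^2$, contrary to Lemma 3.2. This proves the claim.

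Fix an inner $a$ and a sector $\Sigma$. By the claim, an interval of length $2^{a-1}$ contains at most $\delta2^a+1$ sites of $Q$ with a branch in $2^a\Sigma$. So there are at most $3B(\delta+1/M)$ such sites altogether. Summing over $a$ and $\Sigma$ gives
$$\sum_i\beta(Q,i)\le CB(\delta M+\log M).$$
Choose $\delta$ small and then $M_0$ large. ∎

Shrinking $\eta$ preserves the conclusion. We may therefore assume that elements of $\mathcal V_\eta$ are $2$-bi-Lipschitz for the chordal metric on $\mathbb R^m\cup\{\infty\}$.

### 4.3. Proof of Theorem 4.1

Partition $\mathbb H^n$ into the Voronoi cells of a maximal $\frac12$-separated set. Let $X_l$ be the cell containing $\gamma_j^{-1}x_l$. We will bound the Shannon entropy $H(X_0)$.

Fix $k$, write $Q=I_k$, and define $i$ by $I_{k+M}=Q_i$. Call $j$ *good* if $(Q,i)$ is a site and $\beta(Q,i)\le\alpha M$. By Lemma 4.3 and Markov's inequality,
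$$\mathbb P(j\text{ is not good})\le\mathbb P(I_k\text{ is not flat})+\alpha+C/M.\tag{4.3}$$

Consider the good indices with a given value of $X_{k+M}$, and put $\Phi_j=\gamma_j^{-1}F_Q\tau_i$. The point $\Phi_j(0,1)$ is within $2$ of the given cell, so these elements lie in a left translate of a fixed compact subset of $G$. We can thus divide the indices into at most $C_\eta$ classes such that $\Phi_j^{-1}\Phi_{j'}\in\mathcal V_\eta$ within each class.

Fix a class and an index $j_0$ in it, and put $\xi_j=\Phi_{j_0}^{-1}\Phi_j(\infty)$. For $j,j'$ in the class, $w=\Phi_j^{-1}\Phi_{j'}(\infty)$ is a branch of the site of $j$. The chordal distance between $\xi_j$ and $\xi_{j'}$ lies between $1/(2|w|)$ and $4/|w|$. Hence, for each $j$, those distances that are at least $4/B$ occupy at most $4\alpha M$ dyadic ranges. By Lemma A.1, the points $\xi_j$ are covered by $e^{C\alpha M}$ sets of diameter at most $8/B$.

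If $\xi_j$ and $\xi_{j'}$ lie in one of these sets, then $|w|\ge B/16$. So $\Phi_j^{-1}\Phi_{j'}=\nu_ws$ moves $(0,B)$ a bounded distance. Moreover, $\Phi_j(0,B)$ is within $1$ of $\gamma_j^{-1}x_k$. It follows that, given $X_{k+M}$, the variable $X_k$ takes at most $C_\eta e^{C\alpha M}$ values on good indices.

Now condition on whether $j$ is good. On the complementary event use (4.1), (4.3) and Lemma A.2. This yields
$$H(X_k\mid X_{k+M})\le C_\eta+C\alpha M+CM\,\mathbb P(I_k\text{ is not flat})+C\,\mathbb E\sum_{l=k+1}^{k+M}\Delta_l.$$
Lemma A.2 also bounds the contribution of the last incomplete block by $C(M+\epsilon K)$. With (ii), it gives $H(X_K)\le C(1+\epsilon K)$. Summing over $k$ and using Lemma 4.2, we obtain
$$H(X_0)\le\Big(C\alpha+\frac{C_\eta}M\Big)K+C_M(\epsilon K+1).$$
Choose $\alpha$, $\eta$, $M$, $\epsilon$ and $K_0$, in this order, so that the right side is at most $K/10$.

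If $|J|\ge2^{K-1}$, then the entropy of $X_0$ conditioned on the event $j\in J$ is at most $K/5$. So some cell accounts for at least $2^{K-1}e^{-K/5}$ indices of $J$. For large $K$ this is at least $2^{K/2}$. ∎

## 5. Paths in the orbit

From now on $\Gamma<G$ is discrete and torsion-free, with finite symmetric generating set $S$. Put $L=\max_{s\in S}d(o,so)$. Constants may now depend on $\Gamma$, $S$ and the parameter $A$ below.

An *orbit path* is a sequence $p_i=g_io$, $0\le i\le N$, with $g_i^{-1}g_{i+1}\in S$. Writing $p_i=(\zeta_i,h_i)$, we have $|\zeta_{i+1}-\zeta_i|\le e^Lh_i$. The *trace* $\zeta:[0,N]\to\mathbb R^m$ is the piecewise linear interpolation of the points $\zeta_i$.

**Lemma 5.1.** *Suppose an orbit path has heights at most $A$. Let $0=t_0<\dots<t_{2^K}\le N$, and put $z_j=\zeta(t_j)$ and $T_j=t_{j+1}-t_j$. Suppose $|z_{j+1}-z_j|\ge1$ for all $j$. Then $T_j\ge1/C$, and there are integers $i(j)\in(t_j-1,t_{j+1})$ such that the elements $\gamma_j=g_{i(j)}$ satisfy*
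$$\mathbb E\,d(x_K,\gamma_jo)\le3\log(1+2^{-K}N)+C.$$

*Proof.* The trace has speed at most $Ae^L$, which gives the bound on $T_j$. On some edge overlapping $[t_j,t_{j+1}]$ its speed is at least $1/T_j$. Let $p_{i(j)}$ be the initial vertex of that edge, so that $h_{i(j)}\ge e^{-L}/T_j$. Applying (2.1) with $r=C(1+T_j)$ gives $d(x_K,p_{i(j)})\le3\log(1+T_j)+C$. Now use Jensen's inequality. ∎

We regard a function on $\mathbb R^m$ as a function on $\mathbb H^n$ that ignores the height.

**Proposition 5.2.** *For every $A\ge1$ there is $R_0$ such that the following holds for $R\ge R_0$, in any upper half-space coordinates. Let $p_0,\dots,p_N$ be an orbit path with heights at most $A$ and $N\le AR$. Let $f:\mathbb R^m\to\mathbb R$ be $1$-Lipschitz, with $f(p_N)-f(p_0)\ge R$. Suppose that $y=(\zeta_0,R)$ satisfies $d(y,\mathcal O)\ge\log R-A$.*

*Then there is $g\in\Gamma$ with $f\circ g\ne f$ that moves every point within distance $A$ of $y$ by less than $\mu$.*

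*Proof.* Assume $f(p_0)=0$, and choose $K$ with $2^K\le R<2^{K+1}$. Let $t_j$ be the first time at which $f(\zeta(t))=j$, and define $z_j$ and $\gamma_j$ by Lemma 5.1. We have $R/2\le r_0\le CR$, so $d(x_0,y)\le C$. Thus (ii) and (iii) of Theorem 4.1 hold for large $R$.

To check (i), put $s_k=2^{k-K}r_k$. Since $f$ is $1$-Lipschitz, $s_k\ge1$. By the triangle inequality $(s_k)$ is a submartingale. Also $\mathbb Es_K\le C$, because the trace has length at most $CR$. With $\Psi(s)=s-\log s$ and $q_k=s_k/s_{k-1}$, we have
$$\Psi(s_k)-\Psi(s_{k-1})=(1-s_{k-1}^{-1})(s_k-s_{k-1})+(q_k-1-\log q_k).$$
The first term on the right has nonnegative expectation. Hence $\mathbb E\sum_k(q_k-1-\log q_k)\le C$. Since
$$\Delta_k=|\log q_k|\le\tfrac\epsilon2+C_\epsilon(q_k-1-\log q_k),$$
condition (i) holds for large $R$.

Apply Theorem 4.1 to $J=\{j:T_j\le2^{1-K}N\}$. For $j\in J$ we have $|f(\gamma_jo)-j|\le C$. For at least $2^{K/2}$ of these indices, the isometries $\gamma_j^{-1}$ send $y$ into a common set of bounded diameter. By compactness, a definite proportion of them agree with one another to within less than $\mu$ on the ball of radius $A$ about $y$. For large $R$, two of the corresponding indices $j,j'$ are so far apart that $f(\gamma_jo)\ne f(\gamma_{j'}o)$. Take $g=\gamma_{j'}\gamma_j^{-1}$. ∎

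### 5.1. The path under a bridge

Given a long bridge $[a,b]$, put $R=\cosh(\frac12d(a,b))$. Choose coordinates in which its midpoint is $y=(0,R)$ and its endpoints are $(\mp\sqrt{R^2-1}\,e_1,1)$. By (2.1),
$$d((z,h),\mathcal O)\ge\log h-c_0-2\qquad\text{for }|z|\le2R,\ h\le R.\tag{5.1}$$
In particular, orbit points in this box have height at most $e^{c_0+2}$.

Follow a word geodesic from $a$ towards $b$, and stop at the first vertex at horizontal distance at least $R/2$ from $a$. We call this the *path under the bridge*. If $R$ is large, induction along the path shows that it stays in the box. So its heights are at most $e^{c_0+2}$.

## 6. Quadratic gaps imply geometric finiteness

We prove Theorem 1.1. The implication (2)⇒(1) is Floyd's inequality [Flo, Tuk].

Assume (1). Then $\rho$ has finite kernel and discrete image. The inequality passes to the image and to finite-index subgroups, and geometric finiteness passes to finite extensions. By Selberg's lemma we may assume that $\Gamma<G$ is torsion-free and
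$$|\gamma|\le C_0e^{d(o,\gamma o)/2}\qquad\text{for all }\gamma\in\Gamma.\tag{6.1}$$

Suppose $\Gamma$ is not geometrically finite. Then there is a sequence of thick points $x$ in the convex hull of the limit set with $d(x,\mathcal O)\to\infty$. Each lies within $c_0$ of a bridge $[a,b]$, and the corresponding numbers $R$ tend to infinity. We suppress the index of the sequence; all constants below are uniform along it.

**Step 1: the bridge crosses a thin part.** By (6.1), the path under the bridge has at most $2C_0R$ edges. Let $f$ be horizontal distance from $a$. Consider two subpaths: the initial one ending when $f$ first reaches $R/8$, and the final one starting at the last vertex with $f\le R/4$. Along each, $f$ increases by at least $R/8$.

Put $\kappa=1/(32C_0)$. On each subpath choose a vertex $p_i$ minimizing $f(p_i)-\kappa i$, as in Pliss's lemma. Then $f(p_{i+l})-f(p_i)\ge\kappa l$ along the rest of the subpath, and the total remaining increase of $f$ is at least $R/16$. Taking $l=1$ shows that $p_i$ has height at least $\kappa e^{-L}$.

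Call the two chosen vertices $p$ and $p'$. Their horizontal distance lies between $R/9$ and $2R$. Hence
$$d(p,p')=2\log R+O(1),\quad\text{and the midpoint of }[p,p']\text{ is within }O(1)\text{ of }y.\tag{6.2}$$

For $r\le R/16$, the function $f$ increases by at least $r$ within $\lceil r/\kappa\rceil$ steps of $p$, and likewise for $p'$. By (5.1), Proposition 5.2 applies at every scale $r\in[R_0,R/16]$, with a fixed $A\geq 32$. So the vertical segments above $p$ and $p'$, between heights $R_0$ and $R/16$, consist of thin points.

The tops of these segments are within distance $32$ of each other, so a single nontrivial element moves both by less than $\mu$. Therefore $P(\cdot)$ takes the same value $P$ on both segments. The bottoms of the segments are at bounded distance from $p$ and $p'$ respectively.

**Step 2: the thin part is a fixed cusp.** By Lemma 2.1, after translating by $\Gamma$ and passing to a subsequence, we may assume that $p=o$, that $P$ is fixed, and that $p'$ lies in a fixed $P$-orbit. We may also assume that the vertical segments from $p$ converge to a ray $\sigma$ from $o$ to a point $\xi$.

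By (5.1), $d(\sigma(t),\mathcal O)\ge t-C$. For large $t$, some nontrivial element of $P$ moves $\sigma(t)$ by at most $\mu$. Since $P$ acts freely and properly discontinuously on the complement of its fixed points in $\overline{\mathbb H^n}$, it must fix $\xi$. A loxodromic axis stays at bounded distance from $\mathcal O$, so $P$ is parabolic.

Now use coordinates with $\xi=\infty$ and $o=(0,1)$. The estimate along $\sigma$ shows that the heights of all orbit points are bounded above. The heights of $p$ and $p'$ are fixed, so by (6.2) the height of $y$ is comparable to $R$. Since $a$ and $b$ are at distance $\log R+O(1)$ from $y$, their heights are at least some fixed $h_1>0$.

Let $V\subset\mathbb R^m$ be an affine subspace on which $P$ acts cocompactly. We need the following observation.

($*$) *For each $D$ there is $h_0$ such that every point $x'$ within $D$ of $V\times[h_0,\infty)$ is thin, with $P(x')=P$.*

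By cocompactness, it suffices to consider points near $(z,h)$ with $z$ in a compact subset of $V$. Taking powers, choose a nontrivial $g\in P$ whose rotational part is as close to the identity as we wish. In coordinates rescaled to put $(z,h)$ at $(0,1)$, the map $g$ tends to its rotational part as $h\to\infty$. This proves ($*$).

**Step 3: orbit points of height at least $h_1$ stay near $V$.** Now let $f$ be Euclidean distance to $V$. This function is $P$-invariant. Suppose that $q=(z,h)\in\mathcal O$ has $h\ge h_1$ and that $R'=f(q)-f(o)$ is very large.

Translating $q$ by $P$, we may assume $|z|\le R'+C$. Then $d(o,q)\le2\log R'+C$. By (6.1), there is an orbit path from $o$ to $q$ with at most $CR'$ edges. Since all orbit heights are bounded above, Proposition 5.2 applies. It gives $g\in\Gamma$ that moves $(0,R')$ by less than $\mu$ and does not preserve $f$. But $g\in P$ by ($*$), a contradiction.

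**Step 4: conclusion.** By Steps 2 and 3, the points $a$ and $b$ have heights bounded above and below, and lie at bounded horizontal distance from $V$. Hence $[a,b]$, and with it $x$, lies within a fixed distance $D$ of $V\times[1,\infty)$. Choose $h_0$ for this $D$ by ($*$).

The set $V\times[1,h_0]$ is at bounded distance from $\mathcal O$, whereas $d(x,\mathcal O)\to\infty$. So eventually $x$ lies within $D$ of $V\times[h_0,\infty)$, and is thin. This contradicts the choice of $x$. ∎

## 7. Subquadratic gaps

We prove Theorem 1.2 with $\epsilon_n=\epsilon/4$, where $\epsilon$ is the constant of Theorem 4.1.

Suppose $\Gamma$ satisfies the hypotheses but is not convex cocompact. By Lemma 2.2 there are bridges with $R\to\infty$. The path under such a bridge has
$$N\le CR^{2/(2-\epsilon_n)}\le CR^{1+\epsilon_n}$$
edges. The distance $r_0$ between the ends of its trace lies in $[R/2,R]$. Choose $K$ with $2^K\le r_0<2^{K+1}$.

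Split the trace at a point equidistant from its two ends. Repeat this on each piece, for $K$ generations in all, to obtain times $t_0<\dots<t_{2^K}$. At every step $r_k\ge r_{k-1}/2$. In particular $r_K\ge1$, so Lemma 5.1 supplies elements $\gamma_j$. Moreover, the sum defining $\Delta$ telescopes:
$$\Delta=\log(2^Kr_K/r_0)\le\log r_K\le\log(CT_j).$$
Jensen's inequality, Lemma 5.1 and (5.1) now give
$$\mathbb E\Delta\le\epsilon_nK+C,\qquad\mathbb E\,d(x_K,\gamma_jo)\le3\epsilon_nK+C,\qquad d(x_0,\mathcal O)\ge K\log2-C.$$
So Theorem 4.1 applies for large $R$. Some set of diameter at most $1$ contains $\gamma_j^{-1}x_0$ for at least $2^{K/2}$ indices $j$.

A word geodesic does not repeat vertices, and $T_j\ge1/C$. Hence each element of $\Gamma$ occurs as $\gamma_j$ for boundedly many $j$. We have found arbitrarily many points of a single $\Gamma$-orbit in a set of diameter at most $1$. This contradicts the lower bound on the injectivity radius. ∎

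## 8. Higher rank

Quadratic gaps alone do not imply relative domination in $\mathrm{GL}(d,\mathbb R)$.

**Example 8.1.** Let $\rho_1,\rho_2:F_2\to\mathrm{SL}(2,\mathbb R)$ be discrete and faithful, with $\rho_1$ convex cocompact and $\rho_2$ of finite covolume. The first singular value gap of $\rho_1\otimes\rho_2$ is the smaller of the gaps of the two factors, so it grows at least quadratically.

Choose $\gamma$ with $\rho_2(\gamma)$ parabolic. Its image under $\rho_1\otimes\rho_2$ is not proximal, so $\gamma$ would have to be peripheral in any relatively dominated structure [Zhu, §4.2]. But the norms of the powers of this image grow exponentially, which violates the upper domination condition.

This example is not transverse, and its source group is hyperbolic. We leave the following open.

**Question 8.2.** Suppose $\rho:\Gamma\to\mathrm{GL}(d,\mathbb R)$ satisfies $\frac{\sigma_1}{\sigma_2}(\rho(\gamma))\ge c|\gamma|^2$. Is $\Gamma$ hyperbolic relative to virtually nilpotent subgroups? If distinct limit flags are also transverse, is $\rho$ relatively Anosov?

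## Appendix A. Counting lemmas

**Lemma A.1.** *Let $X\subset S^m$ be finite and let $\delta>0$. Suppose that for each $x\in X$, the distances from $x$ to points of $X$ that are at least $\delta$ lie in at most $q$ of the intervals $(2^{-a-1},2^{-a}]$, $a\in\mathbb Z$. Then $X$ is covered by $C^q$ sets of diameter at most $2\delta$, where $C=C(m)$.*

*Proof.* Let $D$ be the diameter of $X$, and suppose $D>2\delta$. Every point of $X$ is at distance at least $D/2$ from some other point, so $q\geq1$. Partition $X$ into at most $C$ sets of diameter at most $D/8$. Each satisfies the hypothesis with $q-1$ in place of $q$. Conclude by induction. ∎

**Lemma A.2.** *Let $X,X'$ be the cells of §4.3 containing two random points at distance $D$, all defined on a finite probability space. Then $H(X\mid X')\le C(1+\mathbb ED)$, where $C=C(n)$.*

*Proof.* Given $X'$ and $\lceil D\rceil$, there are at most $e^{C(1+\lceil D\rceil)}$ possibilities for $X$, by comparing volumes. Also $H(\lceil D\rceil)\le1+\mathbb E\lceil D\rceil$, by comparison with a geometric distribution. ∎
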